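# The law of the circumference of weakly supercritical random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of the length of the longest cycle in $G(n,(1+\varepsilon)/n)$ throughout the weakly supercritical regime, where $\varepsilon\to0$ and $\varepsilon^3n\to\infty$. The fluctuations are Gaussian and of order $\sqrt{\varepsilon n}$, and we find the variance of the limit in closed form. The proof compares the heaviest cycle of the weighted kernel with a matching-type problem, to an accuracy finer than the fluctuations.

## 1. Introduction

### 1.1. Motivation and results

The *circumference* $L(G)$ is the length of a longest cycle in a graph $G$. Ajtai, Komlós and Szemerédi [1] showed that $L(G(n,c/n))$ is linear in $n$ for $c>1$, and Anastos and Frieze [6] found a scaling limit for large $c$. Anastos, Erde, Kang and Pfenninger [5] proved a central limit theorem for $c\ge20$. Their argument needs the strong $4$-core, and they point out that it does not seem to apply below the threshold for a $3$-core.

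We consider the other end of the supercritical range, where $c=1+\varepsilon$ with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$. Here Łuczak [16] showed that the circumference has order $\varepsilon^2n$. Anastos [4] and Kemkes and Wormald [14] placed it between $1.581\varepsilon^2n$ and $1.7395\varepsilon^2n$, and the constant is asked for in [15, Open Question 5.1.3]. Gaussian limits in this regime are known for the giant component and its $2$-core [19]. We prove one for the circumference.

Let $\mathsf C=\sum_{k\ge1}\sin(k\pi/3)/k^2=1.01494\ldots$, and put
$$h=\frac38+\frac{\pi}{4\sqrt3},\qquad \sigma^2=\frac32+\sqrt3\,\pi+\frac{\pi^2}{3}+\frac{\pi\log3}{2\sqrt3}-\frac{5\,\mathsf C}{\sqrt3}=8.2977\ldots$$

**Theorem 1.1.** *Let $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, and let $G\sim G(n,\frac{1+\varepsilon}{n})$. There is a deterministic sequence $\mu_n=(2h+o(1))\varepsilon^2n$ such that*
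$$\frac{L(G)-\mu_n}{\sqrt{\varepsilon n}}\ \xrightarrow{\ d\ }\ \mathcal N(0,\sigma^2).$$

No rate is assumed in either condition on $\varepsilon$. As in [5, 12], the centring is not known to the accuracy of the fluctuations.

### 1.2. Proof methods

A longest cycle of $G$ corresponds to a heaviest cycle in its kernel. The kernel is an almost cubic random multigraph with $m\sim2\varepsilon^3n$ edges and almost exponential weights.

We relax the problem by allowing many cycles, and also paths at a penalty, in the spirit of Wästlund [21]. We then cut slightly fewer than $\sqrt m$ edges and give the loose ends random weights. These *pins* change the optimum by $o(\sqrt m)$, but make distant modifications of the graph act almost additively. The effect of a modification is therefore described by a recursion on the cubic tree. We solve the recursion and show that its solution is a function of the edge weights. This gives a central limit theorem for the relaxed problem.

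To return to a single cycle, we show by switchings that the relaxed optimum has at most $m^{1/2-\Omega(1)}$ cycles. We merge its components by Pósa rotations [20], at polylogarithmic cost each.

The recursion is the zero-temperature form of the cavity equations of Marinari and Semerjian [17]. Its treatment follows the objective method of Aldous [2] and the notion of endogeny of Aldous and Bandyopadhyay [3]. Lemma 3.1 is a zero-temperature relative of the pinning lemma, which was used for a central limit theorem in [9]. Locality has previously given central limit theorems for weighted matchings [8, 13]. Variance formulas like that of Lemma 5.2 occur in replica computations [18]. The heaviest-cycle problem on the kernel was studied in [4, 11, 14].

### 1.3. Structure of the paper

Section 2 deduces Theorem 1.1 from a theorem on weighted kernels. Section 3 introduces the relaxed problem, Section 4 analyses the recursion, and Section 5 proves the central limit theorem for the relaxation. Section 6 passes to a single cycle, and Section 7 discusses what remains open. The constants are computed in Appendix A.

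## 2. Proof of Theorem 1.1

### 2.1. Weighted kernels

Let $\mathbf d$ be a degree sequence with sum $2m$ and all entries at least $3$, of which $n_j$ equal $j$. Let $K$ be the corresponding configuration multigraph. Give its edges independent weights $w_e=\theta\ell_e$, where $\ell_e$ is geometric on $\{1,2,\dots\}$ with mean $1/\theta$. For $\theta=0$, take $w_e$ to be exponential with mean $1$.

Write $S=\sum_ew_e$, and let $L(K)$ be the largest weight of a cycle. A sequence of pairs $(\mathbf d,\theta)$ is *admissible* if
$$m\to\infty,\qquad\theta\to0,\qquad\max_id_i=o(\log m),\qquad\sum_{j\ge4}j^3n_j=o(m).$$
Put $V=\sigma^2/2-5h^2=0.7172\ldots$

**Theorem 2.1.** *There are numbers $\Psi(\mathbf d,\theta)$ such that the following hold along admissible sequences.*

1. *$L(K)/m\to h$ in probability.*
2. *For each fixed $a\in\mathbb R$,* $\ \dfrac{L(K)-\Psi-a(S-m)}{\sqrt m}\xrightarrow{d}\mathcal N(0,V-2ah+a^2)$.
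3. *If $|n_3-n_3'|=O(\sqrt m)$ and $\sum_{j\ge4}j|n_j-n_j'|=o(\sqrt m)$, then*
$$\Psi(\mathbf d,\theta)-hm=\Psi(\mathbf d',\theta)-hm'+o(\sqrt m).$$

In particular, the heaviest cycle of the random cubic multigraph with exponential weights is asymptotically normal.

### 2.2. From the kernel to the random graph

Let $N$ be the number of edges in the $2$-core of the largest component of $G$, and let $\mathbf d$ be the degree sequence of its kernel. We use three known results.

- **(G1)** With high probability (whp), every cycle outside the largest component has length $o(\varepsilon^2n)$ [16].
- **(G2)** There is a deterministic $N_0\sim2\varepsilon^2n$ such that $(N-N_0)/\sqrt{\varepsilon n}\to\mathcal N(0,12)$. This is the near-critical case of the joint limit theorem of [19] for the order and the excess of the $2$-core.
- **(G3)** Let $\Lambda$ be normal with a suitable mean $\Lambda_0\sim2\varepsilon$ and variance $1/(\varepsilon n)$. Take $n$ independent $\mathrm{Poisson}(\Lambda)$ variables, keep those that are at least $3$, and condition their sum to be even. Every property that this sequence has whp also holds whp for $\mathbf d$ [10, Theorem 2].

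First and second moments in (G3) give a deterministic admissible sequence $\mathbf d^0$, with $m_0\sim2\varepsilon^3n$ edges, such that
$$n_3-n_3^0=O_{\mathbb P}(\sqrt{m_0}),\qquad\sum_{j\ge4}j|n_j-n_j^0|=O_{\mathbb P}(\sqrt{\varepsilon m_0}).$$
They also show that $\mathbf d$ is admissible whp. Set $\theta=m_0/N_0\sim\varepsilon$. Then $N-m/\theta=O_{\mathbb P}(\sqrt m/\theta)$.

Given $(\mathbf d,N)$, the $2$-core is uniform among connected simple graphs with its degrees. It can be generated by taking $K$, choosing the path lengths as a uniform composition of $N$ into $m$ positive parts, and conditioning on being simple and connected.

This conditioning is asymptotically void. Indeed, $K$ is connected whp (see Section 6.2), and it has $O_{\mathbb P}(1)$ loops and double edges, each of which is too short with probability $O(\varepsilon)$. So we may fix $(\mathbf d,N)$ obeying the bounds above and study $L_N$, the longest cycle in $K$ with these lengths.

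Couple the compositions for all totals by the Pólya urn, which adds a unit to an edge with probability proportional to its length. Let $T$ be an independent sum of $m$ geometric variables of mean $1/\theta$. Then $(\theta L_T,\theta T)$ has the law of $(L(K),S)$, and $N-T=O_{\mathbb P}(\sqrt m/\theta)$. By Theorem 2.1(1), both $L_T/T$ and $L_N/N$ tend to $h$ in probability. We claim that
$$L_N-L_T=h(N-T)+o_{\mathbb P}(\sqrt m/\theta).\tag{2.1}$$

Let $N_1\le N_2$ be the two totals. The increment $L_{N_2}-L_{N_1}$ is at least the number of new units on a fixed cycle that is longest at time $N_1$. Given the state at that time, this number has mean $(N_2-N_1)L_{N_1}/N_1$ and variance $O(N_2-N_1)$.

The increment is also at most the number of new units on a fixed cycle that is longest at time $N_2$. Given the state at that time, this number is hypergeometric with mean at most $(N_2-N_1)L_{N_2}/(N_2-m)$. Since $m=o(N_2)$, (2.1) follows.

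Now (2.1) and parts (2) and (3) of Theorem 2.1, with $a=h$, give
$$\theta(L_N-hN)=L(K)-hS+o_{\mathbb P}(\sqrt m)=\Psi(\mathbf d^0,\theta)-hm_0+\sqrt{(V-h^2)m}\;Z,$$
where $Z$ is asymptotically standard normal conditionally on $(\mathbf d,N)$. Put $\mu_n=hN_0+(\Psi(\mathbf d^0,\theta)-hm_0)/\theta$, and note that $m/\theta^2\sim2\varepsilon n$. By (G1) and (G2), the limit of $(L(G)-\mu_n)/\sqrt{\varepsilon n}$ is normal with variance
$$12h^2+2(V-h^2)=\sigma^2 .$$
Finally, $L_N/N\to h$ gives $\mu_n\sim2h\varepsilon^2n$. ∎

## 3. Notation and preliminaries

From now on $(\mathbf d,\theta)$ is admissible. We truncate the weights at $\log^2m$, which whp changes nothing. Put $\lambda=\log^9m$ and $\gamma=1/25$. The letters $C,\kappa,\delta$ denote positive absolute constants, which may vary.

### 3.1. The relaxed problem

A *network* is an edge-weighted multigraph with weighted dangling half-edges, called *stubs*. Every vertex carries a *spare* stub of weight $-\lambda$. A *solution* is a set of edges and stubs in which every vertex has degree $0$ or $2$. Let $F$ be the largest weight of a solution.

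Let $F_0(K)$ be the optimum on $K$ when the spares are the only stubs. We define $\Psi=\mathbb EF_0(K)$. Clearly $L(K)\le F_0(K)$.

Let $t\sim m^{1/2-\beta}$ be even. The absolute constant $\beta\in(0,1/20]$ is fixed in Lemma 6.1, and no earlier constant depends on it. The network $\mathcal N=\mathcal N(\mathbf d,t)$ is obtained from $K$ by cutting $t/2$ random edges. The resulting $t$ stubs, labelled at random, are the *pins*. They receive independent weights $z_i$, uniform on $[-3\lambda,3\lambda]$.

A vertex left with degree $1$ can be repaired by adding its spare, or by removing the spare if it is already used. So changing one edge or stub changes $F$ by $O(\lambda)$, and
$$F(\mathcal N)=F_0(K)+O(\lambda t).\tag{3.1}$$

Let $\mathcal E$ be the event that some vertex carries three pins. Then $\mathbb P(\mathcal E)=O(t^3/m^2)=O(1/t)$.

Suppose the vertex of pin $i$ carries at most one other pin. Then that pin can be put into, or taken out of, any solution at a cost of at most $2\lambda$, not counting $z_i$. One exchanges it for a spare or an edge at that vertex, and repairs. In particular, such a pin is used by every optimal solution if it is *heavy*, meaning that $z_i>2\lambda$.

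For a set $I$ of pins and $J\subseteq I$, let $W(J)+3\lambda|J|$ be the optimum when the pins of $J$ have weight $3\lambda$ and those of $I\setminus J$ have weight $-3\lambda$. Then
$$F=\max_{J\subseteq I}\Big(W(J)+\sum_{j\in J}z_j\Big).$$
Outside $\mathcal E$, $W(J)$ is the best weight of a solution that uses exactly the pins $J$ of $I$, not counting their weights. The *field* of pin $i$ is $g_i=W(\{i\})-W(\varnothing)$, computed with $I=\{i\}$. It lies in $[-3\lambda,3\lambda]$ and does not depend on $z_i$.

### 3.2. Additivity

We call an error *negligible* if its absolute value is at most $m^{o(1)}$ and has mean at most $m^{o(1)}/t$. All moments of a negligible error tend to zero.

**Lemma 3.1.** *If $I$ is a fixed set of $o(\log m)$ pin labels, then $\max_{J\subseteq I}|W(J)-W(\varnothing)-\sum_{j\in J}g_j|$ is negligible.*

*Proof.* Fix distinct $i,j\in I$, and fix the weights of the pins in $I\setminus\{i,j\}$ at values $\pm3\lambda$. Call $j$ and the pins outside $I$ *free*. Their weights are continuous, so the set of free pins used by an optimal solution is almost surely unique. We claim that this set changes in at most one element when $z_i$ moves from $-3\lambda$ to $3\lambda$.

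Let $M$ and $M'$ be optimal before and after the change. We may assume that only $M'$ uses $i$. At each vertex, $M\triangle M'$ has degree $0$, $2$ or $4$. Pair up its elements there, pairing an element of $M$ with one of $M'$ when the degree is $4$. Starting at $i$ and following the pairing gives a trail $P$ that ends at another stub.

Both $M\triangle P$ and $M'\triangle P$ are solutions, and together they contain the same elements as $M$ and $M'$. Only the first uses $i$. Hence they are optimal after and before the change, respectively. The trail $P$ contains at most one free pin, which proves the claim.

The free pins are exchangeable, so the use of $j$ changes with probability at most $1/(t-|I|)$. If $g$ and $g'$ are the two fields of $j$, this probability equals $\mathbb E|g-g'|/(6\lambda)$. So every mixed second difference of $W$ has mean absolute value $O(\lambda/t)$.

There are $m^{o(1)}$ such differences. Also, $g_j$ lies between the least and the greatest of the first differences of $W$ in direction $j$. The lemma follows by summing. ∎

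We use the lemma as follows. Expose a part $U$ of $\mathcal N$, consisting of a bounded number of vertices with their edges, or of random edges. Do not expose which vertices outside $U$ are reached. With probability $1-m^{o(1)}t/m$, the exposure meets no further pin and closes no cycle.

In that case, delete $U$ and turn the loose half-edges into pins with fresh weights. The result $\mathcal N'$ is again a network of the form $\mathcal N(\mathbf d',t')$. It is independent of the weights in $U$, and the loose half-edges form a uniformly random set $I$ of its pins. Lemma 3.1 gives
$$F(\mathcal N)=W(\varnothing)+F(U^g)+\text{a negligible error}.\tag{3.2}$$
Here $U^g$ is $U$ with the field $g_j$ of $\mathcal N'$ added to the weight at each loose end. If $U$ is one edge $e$, then
$$F(U^g)=(w_e+g+g')_+ .$$
Adding one more pin to $I$ shows that its fields in $\mathcal N$ and $\mathcal N'$ differ negligibly.

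## 4. The fields

### 4.1. An approximate recursion and a tail bound

Let $\mu$ be a law on $\mathbb R$. Let $X_1,X_2,\dots$ be independent copies of $X=g+w$, where $g\sim\mu$ and $w$ is an independent edge weight. Let $M_1\ge M_2$ be the two largest of $X_1,\dots,X_{d-1},-\lambda$. Write $\mathcal T_d\mu$ for the law of
$$Y=M_1-(M_1+M_2)_+=\min(M_1,-M_2).$$
This is the field of a pin at a vertex of degree $d$ whose other edges are replaced by stubs of weights $X_k$. Let $\mathcal T\mu$ be the mixture over a size-biased degree $d$.

Let $\hat\mu$ be the empirical law of $g_1,\dots,g_t$, and let $d_W$ be the $L^1$-Wasserstein distance.

**Lemma 4.1.** *With probability at least $1-m^{-\gamma}$, we have $d_W(\hat\mu,\mathcal T\hat\mu)\le m^{-\gamma}$.*

*Proof.* Let $\eta=m^{-1/10}$, and let $\phi$ be $\eta^{-1}$-Lipschitz with $|\phi|\le1$. Put $\xi_i=\phi(g_i)-\int\phi\,d\mathcal T_{d(i)}\hat\mu$, where $d(i)$ is the degree of the vertex of pin $i$.

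Expose the vertices of pins $1$ and $2$. By (3.2), $d_W(\hat\mu(\mathcal N),\hat\mu(\mathcal N'))$ is negligible. Also, up to negligible errors, $g_1$ and $g_2$ are conditionally independent given $\mathcal N'$ and the two degrees, with laws $\mathcal T_{d(i)}\hat\mu(\mathcal N')$. Hence $|\mathbb E\xi_1\xi_2|\le m^{o(1)}/(\eta t)$, and the same bound holds for $\mathbb E(t^{-1}\sum_i\xi_i)^2$.

The empirical law of the $d(i)$ is within $m^{o(1)}t^{-1/2}$ of the size-biased law in mean. Take $\phi$ to be a ramp of width $\eta$ and integrate over its position in $[-5\lambda,5\lambda]$. This gives
$$\mathbb E\,d_W(\hat\mu,\mathcal T\hat\mu)\le2\eta+m^{o(1)}(\eta t)^{-1/2}\le3\eta.$$
Markov's inequality completes the proof. ∎

**Lemma 4.2.** *If $\mu$ has bounded support and $d_W(\mu,\mathcal T\mu)\le m^{-\gamma}$, then $\mu(|g|>y)\le Ce^{-\kappa y}+Cm^{-\gamma}$ for all $y\ge0$.*

*Proof.* We use two consequences of the definition of $Y$.

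- $|Y|$ is at most the second largest of $|X_1|,\dots,|X_{d-1}|$.
- For $y\ge0$, $\ \mathbb P(Y>y)\le2\,\mathbb P(X>y)\,\mathbb P(X<-y)+\mathbb P(d\ge4)\le\frac12+o(1)$.

Put $\Gamma=\mathbb E\big||X_1|-|X_2|\big|$. The law of $w$ gives mass at most $\frac14+o(1)$ to any interval of length $\frac14$, so $\Gamma\ge1/17$.

The second largest of the $|X_k|$ has mean $\mathbb E|X|-\Gamma/2$ if $d=3$, and at most $\mathbb E|X|+d\Gamma$ in general. Since $\mathbb E|Y|\ge\mathbb E|g|-o(1)$, we get for any constant $y_0\ge1$ that
$$\big(\tfrac12-o(1)\big)\Gamma\le\mathbb E|X|-\mathbb E|g|+o(1)\le1-2\mu(g<-y_0)+2\,\mathbb E(w-y_0)_++o(1).$$
By the second fact above, $1-2\mu(g<-y_0)\le2\mu(|g|\le y_0)+o(1)$. For a large constant $y_0$ it follows that $\mu(|g|\le y_0)\ge1/100$ and $\Gamma\le3$. Together these give $\mathbb E|X|\le C$, and hence $\mathbb E|g|\le C$.

Now let $u(y)=\mu(|g|>y)+2e^{-y}$, so that $\mathbb P(|X|>2y)\le u(y)$. The first fact and $\mathbb E\binom{d-1}2=1+o(1)$ give
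$$u(2y+1)\le3u(y)^2+m^{-\gamma}.$$
Iterate this from a constant $y$ at which $u(y)\le1/100$. ∎

By Lemmas 4.1 and 4.2,
$$\mathbb P(|g_1|>y)\le Ce^{-\kappa y}+Cm^{-\gamma}.\tag{4.1}$$
As $|g_1|\le3\lambda$, every moment of $g_1$ is bounded.

### 4.2. The limiting recursion

In the limit, $d=3$, the weights are exponential and the spare plays no role. The recursion becomes
$$g\overset d=Y(X_1,X_2):=-\operatorname{sign}(X_1X_2)\min(|X_1|,|X_2|),\qquad X_k=g_k+w_k.\tag{4.2}$$

**Lemma 4.3.** *Equation (4.2) has at most one solution $\mu_*$ on $\mathbb R$. For this solution and $x\ge0$,*
$$A(x):=\mathbb P(X>x)=\tfrac{\sqrt3}2\sin\psi,\qquad B(x):=\mathbb P(X<-x)=\tfrac12(1-\cos\psi),$$
*where $\psi'=-\sin\psi$ and $\psi(0)=\pi/3$.*

*Proof.* For $x\ge0$ we have $\mathbb P(g>x)=2AB$ and $\mathbb P(g<-x)=A^2+B^2$. Since $w$ is exponential, $X$ has density $f_X(x)=\mathbb P(X>x)-\mathbb P(g>x)$. Therefore
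$$A'=A(2B-1),\qquad B'=B-A^2-B^2.$$
The quantity $A\,(A^2-3B(1-B))$ is constant along this system and tends to $0$. As $A>0$, we get $A^2=3B(1-B)$. With $A(0)+B(0)=1$ this gives $B(0)=1/4$, and the stated functions solve the resulting initial value problem. ∎

By Lemmas 4.1 and 4.2, the laws $\hat\mu$ are tight and every subsequential limit solves (4.2). So $\mu_*$ exists, and $\hat\mu\to\mu_*$ in probability.

By Kolmogorov's extension theorem, the infinite binary tree with exponential edge weights carries fields of law $\mu_*$ that satisfy (4.2) at every vertex. The fields at each depth are independent of one another and of the weights above them.

**Lemma 4.4.** *The field at the root is almost surely a function of the edge weights.*

*Proof.* Take two copies of the fields that are conditionally independent given the weights. We must show that the root fields $g,\tilde g$ agree. Let $D(y)$ be the probability that $y$ lies strictly between $g$ and $\tilde g$. Define $D_X$ likewise for $X$ and $\tilde X$, so that $D_X(y)=\mathbb ED(y-w)$.

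Pass from $(X_1,X_2)$ to $(\tilde X_1,X_2)$, and then to $(\tilde X_1,\tilde X_2)$. A union bound over the two steps gives, for almost every $y$,
$$D(y)\le2\big[D_X(-y)A(|y|)+D_X(y)B(|y|)\big].\tag{4.3}$$
The density $f$ of $\mu_*$ satisfies the same relation with equality:
$$f(y)=2\big[f_X(-y)A(|y|)+f_X(y)B(|y|)\big].$$

Multiply (4.3) by $f_X(-y)>0$ and integrate. The right side becomes $\int D_X(y)f(-y)\,dy$. This equals $\int D(y)f_X(-y)\,dy$, which is the left side. So (4.3) is an equality almost everywhere.

Suppose that $\mathbb P(g\ne\tilde g)>0$. Then $D_X(y)>0$ for all large $y$. By symmetry between the copies, the event $\{X_1<y<\tilde X_1,\ \tilde X_2<y<X_2\}$ has positive probability. On this event, $Y$ crosses the level $-y$ in both steps. So (4.3) is strict at $-y$ for all large $y$, a contradiction. ∎

**Corollary 4.5.** *There are bounded continuous functions $g^{(R)}$ of the weights in the binary tree of depth $R$ with the following property. Evaluate $g^{(R)}$ on the neighbourhood of pin $1$, setting it to $0$ if this is not such a tree. Then*
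$$\lim_{R\to\infty}\limsup_{m\to\infty}\mathbb E\big(g_1-g^{(R)}\big)^2=0.$$

*Proof.* Expose the neighbourhood of the pin to depth $R$. Whp it is a binary tree. The fields at its boundary are asymptotically independent with law $\mu_*$, and independent of the exposed weights. By (3.2), $g_1$ and these weights converge jointly to the tree process. Apply Lemma 4.4, using (4.1) for uniform integrability. ∎

## 5. A central limit theorem for the relaxed problem

On the infinite cubic tree with exponential weights, Lemma 4.4 attaches a field $g_{u\to v}$ to each directed edge. It is a function of the weights on the side of $u$. For an edge $e=uv$ and a vertex $v$, put
$$s_e=w_e+g_{u\to v}+g_{v\to u},\qquad\Phi_v=(M_1+M_2)_+,$$
where $M_1,M_2$ are the two largest of the three values $w_{uv}+g_{u\to v}$ at $v$.

For $e\ni v$, the number $s_e$ is the best local value at $v$ with $e$, minus the best without $e$. Hence
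$$\Phi_v=(s_e)_++\Phi_{v\setminus e},\tag{5.1}$$
where $\Phi_{v\setminus e}$ depends only on the weights on $v$'s side of $e$. Appendix A shows that
$$\mathbb Es_+=\mathbb E[w_e;\,s_e>0]=h,\qquad\mathbb E\Phi=3h,\qquad\tfrac23\operatorname{Var}\Phi-\operatorname{Var}s_+=V.\tag{5.2}$$

Let $\mathcal G$ denote the graph of $\mathcal N$ together with its pins and their weights. We first show that $\mathcal G$ does not contribute to the fluctuations.

**Lemma 5.1.** $\operatorname{Var}\mathbb E[F\mid\mathcal G]=o(m)$.

*Proof.* The positions and weights of the pins contribute $O(\lambda^2t)$, by bounded differences. Average over their weights, and expose the edges one at a time in random order.

The mean square of each martingale increment is at most that of the change in the averaged optimum under one switching. The switching replaces two uniformly random edges $ab,a'b'$ by $ab',a'b$. By (3.2), up to a negligible error, the change is the conditional expectation given the graph of
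$$(w+g_a+g_b)_++(w'+g_{a'}+g_{b'})_+-(w+g_a+g_{b'})_+-(w'+g_{a'}+g_b)_+ .$$
Replace the four fields by their approximations $g^{(R)}$. Whp the four neighbourhoods are disjoint binary trees, and then the conditional expectation vanishes by symmetry. By Corollary 4.5, each increment has mean square $o(1)$, uniformly. ∎

For a square-integrable function $Z$ of the weights on the tree, write $Z=\sum_AZ_A$ for its Hoeffding decomposition over finite sets of edges.

**Lemma 5.2.** $\displaystyle\sum_{A\ni e}\frac{\|((s_e)_+)_A\|_2^2}{|A|}=\frac23\operatorname{Var}\Phi-\operatorname{Var}s_+$.

*Proof.* Fix $A\neq\varnothing$, and let $H$ be the smallest subtree containing it. By (5.1), $(\Phi_v)_A=((s_e)_+)_A$ for $e\ni v$, unless $A$ lies entirely on $v$'s side of $e$.

So all vertices and edges of $H$ have a common component, which we call $F_A$. Each vertex outside $H$ has the same component as its edge towards $H$, and this matches the remaining vertices with the remaining edges. Since $H$ has one more vertex than it has edges,
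$$\sum_v\|(\Phi_v)_A\|_2^2=\|F_A\|_2^2+\sum_{f}\|((s_f)_+)_A\|_2^2 .$$

Divide by $|A|$ and sum over $A\ni e$. By the symmetry of the tree, the last sum becomes $\operatorname{Var}s_+$. The first becomes $\frac23\operatorname{Var}\Phi$, because an edge has $2\cdot2^j$ vertices at distance $j$, while a vertex has $3\cdot2^j$ edges at distance $j$. ∎

**Proposition 5.3.** *For fixed $a$, we have $(F-\mathbb EF-a(S-m))/\sqrt m\to\mathcal N(0,V-2ah+a^2)$ in distribution. Moreover, $\operatorname{Var}F=O(m)$.*

*Proof.* The cut edges contribute $O_{\mathbb P}(t)$ to $S$, so we ignore them. Give the edges independent uniform labels. Condition on $\mathcal G$ and the labels, and reveal the weights in label order. This writes $F-\mathbb E[F\mid\mathcal G]=\sum_e\Delta_e$ as a sum of martingale differences.

Let $\zeta_e$ be the difference at the step $e$ obtained when $F$ is replaced by $(w_e+g^{(R)}+g'^{(R)})_+$. Here the two approximate fields are those at the ends of $e$. Put $\zeta_e=0$ if the neighbourhood of $e$ is not a cubic tree.

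In (3.2) for the edge $e$, the term $W(\varnothing)$ does not depend on $w_e$. So Corollary 4.5 and orthogonality give
$$\mathbb E\Big(\sum_e(\Delta_e-\zeta_e)\Big)^2=\sum_e\mathbb E(\Delta_e-\zeta_e)^2\le(\delta_R+o(1))m,$$
where $\delta_R\to0$ as $R\to\infty$.

Given $\mathcal G$, the variables $\zeta_e-a(w_e-1)$ are centred and uncorrelated, with bounded fourth moments. As functions of the weights and labels, they have a dependency graph of bounded degree. Their sum therefore obeys the central limit theorem for locally dependent variables.

It remains to identify the variance. Let $m\to\infty$ and then $R\to\infty$. An edge is the last of a set $A$ containing it with probability $1/|A|$. So $\mathbb E\zeta_e^2\to V$, by Lemma 5.2 and (5.2). Integration by parts against the exponential law gives
$$\mathbb E\zeta_e(w_e-1)\to\operatorname{Cov}((s_e)_+,w_e)=\mathbb E[w_e;\,s_e>0]=h.$$
Lemma 5.1 completes the proof. ∎

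**Lemma 5.4.** *Keep $t$ and $\theta$ fixed. Deleting two entries $3$ from $\mathbf d$ lowers $\mathbb EF$ by $3h+o(1)$. Deleting an entry $j\ge4$, together with an entry $3$ if $j$ is odd, changes $\mathbb EF$ by $O(j)$.*

*Proof.* In the first case, expose the two vertices in the larger network and three random edges in the smaller one. The two remainders $\mathcal N'$ have the same law. Atypical exposures can be repaired by $m^{o(1)}$ switchings, so they contribute $o(1)$. By (3.2) and (5.2), the difference of the means is $2\,\mathbb E\Phi-3\,\mathbb Es_++o(1)=3h+o(1)$.

The second case is the same, with $\mathbb EF(U^g)=O(j)$ by (4.1). ∎

These estimates hold along every admissible sequence, so they are uniform. Summing them and using (3.1) proves Theorem 2.1(3).

## 6. From the relaxed problem to a single cycle

Break ties between optimal solutions by independent continuous secondary weights on all edges and stubs. Let $M$ be the resulting optimal solution of $\mathcal N$.

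### 6.1. The number of cycles

**Lemma 6.1.** *If $\beta$ is a small enough absolute constant, then the expected number of cycles in $M$ is $O(t)$.*

*Proof.* At most $t$ cycles pass through a vertex carrying a pin. Let $Y_\ell$ count the edges on the other cycles of length at most $\ell$.

Cut a uniformly random edge $e$, obtaining $\mathcal N(\mathbf d,t+2)$. With probability $1/36$, both new pins are heavy. Suppose that this happens and that $e$ was counted by $Y_\ell$. Then every optimal solution uses both new pins, so the new optimum is $M$ with $e$ cut.

Let $\Gamma_\ell$ be the event, in $\mathcal N(\mathbf d,t+2)$, that pin $1$ is heavy and is joined to another pin by a path of the optimum with at most $\ell$ edges. By exchangeability,
$$\mathbb EY_\ell\le\frac{36m}{t+1}\,\mathbb P(\Gamma_\ell).\tag{6.1}$$

We bound $\mathbb P(\Gamma_\ell)$ for $\ell=m^{1/10}$. With probability at least $1-m^{-10}$, a seventh of the pins are heavy. So $\mathbb P(\Gamma_\ell)\le8\,\mathbb P(\Gamma')+m^{-10}$, where $\Gamma'$ also requires that pin $2$ is heavy and is not the other end of the path.

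Let $y=\frac1{20}\log m$ and $I=\{1,2\}$. By Lemma 3.1 and (4.1), with probability $1-m^{-\Omega(1)}$ the event $\mathcal E$ fails and $W(I)>W(\varnothing)-y$. Join pins $1$ and $2$ into an edge $e$ whose weight is conditioned to exceed $y$. If $\Gamma'$ and these two conditions hold, the new optimum is the old one with the two pins replaced by $e$. So $e$ lies within $\ell+1$ steps of a pin along the new optimum.

Apart from the conditioning, which has probability at least $e^{-2y}$, the new network is $\mathcal N(\mathbf d,t)$ with a uniformly marked edge. At most $t(\ell+1)$ of its edges lie that close to a pin along the optimum. Hence
$$\mathbb P(\Gamma_\ell)\le m^{-\Omega(1)}+Ce^{2y}t\ell/m\le Cm^{-\gamma'}$$
for an absolute constant $\gamma'\in(0,1/10]$.

The number of cycles is at most $t+Y_\ell+Y_m/\ell$. By (6.1), its mean is $O(t+m^{1-\gamma'}/t)$. Take $\beta=\gamma'/2$. ∎

### 6.2. Merging the components

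A configuration multigraph with all degrees between $3$ and $m^{0.01}$ is whp a $\delta$-edge-expander [7, Lemma 5.3]. That is, every vertex set holding at most half of the total degree has at least $\delta$ leaving edges per vertex.

Now let $H$ be obtained from such a graph, with an admissible degree sequence, by subdividing $o(m)$ edges once each and adding a matching on the new vertices. Since its maximum degree is $o(\log m)$, its external neighbourhoods satisfy
$$|N_H(A)|\ge|A|/\log^2m\qquad\text{whenever }|A|\le m/10.\tag{6.2}$$

**Lemma 6.2.** *Suppose that $H$ satisfies (6.2). Let $Q$ be a path on at least $b=\lceil4\log^2m\rceil$ vertices of $H$, starting at $o$. Its edges need not belong to $H$. Then at least $m/10$ vertices are ends of paths from $o$ in $H\cup Q$ that omit only $O(\log^5m)$ edges of $Q$.*

*Proof.* We build sets $A_0\subseteq A_1\subseteq\cdots$ and, for each $v\in A_i$, a path $P_v$ from $o$ to $v$. We maintain three properties.

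- Every vertex of $P_v$ outside $Q$ lies in $A_i$.
- Every edge of $Q$ missing from $P_v$ has an end in $A_i$.
- Every maximal interval of $Q$ contained in $A_i$ has at least $b$ vertices.

Let $A_0$ be the last $b$ vertices of $Q$, with initial segments of $Q$ as the paths.

Call $u\in N_H(A_i)$ *fresh* if it has no $Q$-neighbour in $A_i$. At most $2|A_i|/b$ vertices of $N_H(A_i)$ are not fresh. So while $|A_i|\le m/10$, there are at least $|A_i|/(2\log^2m)$ fresh vertices. For each fresh $u$, choose a neighbour $v\in A_i$.

If $u\notin Q$, then $u\notin P_v$. Extend $P_v$ to $u$, and add $u$ to $A_{i+1}$.

If $u\in Q$, then the $Q$-edges at $u$ lie in $P_v$. So its successor $u^+$ on $P_v$ is a $Q$-neighbour outside $A_i$. Rotate by adding $vu$ and deleting $uu^+$, which gives a path ending at $u^+$. Then shorten this path one vertex at a time, following $Q$ away from $u$. Stop after reaching $b$ vertices, or just before a vertex of $A_i$. The edges traversed are present by the second property. Add all these end vertices to $A_{i+1}$.

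The three properties persist. Each new vertex is the $u$ or $u^+$ of at most two fresh vertices, so $|A_{i+1}|\ge(1+\frac1{4\log^2m})|A_i|$. Thus $O(\log^3m)$ rounds suffice, and each round deletes at most $b$ edges from a path. ∎

**Proposition 6.3.** *We have $L(K)=F_0(K)+o_{\mathbb P}(\sqrt m)$, and $L(K)/m\to h$ in probability.*

*Proof.* Let $k=\lceil m^{1/2-\beta/2}\rceil$. Remove $k$ random edges from $K$ and suppress the resulting vertices of degree $2$. Each merged edge keeps the weight of one of its parts. Call the result $K^-$.

With probability $1-m^{-\Omega(1)}$, the removed edges are disjoint and no component consists of suppressed vertices. Then $K^-$ is a weighted configuration multigraph with an admissible degree sequence. Conversely, up to total variation distance $o(1)$, $K$ arises from $K^-$ by inserting the suppressed vertices into independent uniformly random edges and restoring the removed edges. Whp at least $k/2$ of the restored edges join two inserted vertices; we call these *chords*.

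We have $0\le F_0(K)-F_0(K^-)=O(\lambda k)$. By Lemma 5.4, (3.1) and $\lambda t=o(k)$,
$$\mathbb E\big[F_0(K)-F_0(K^-)\big]=O(k).\tag{6.3}$$

Let $M$ be the optimal solution of the pinned network on $K^-$. Write $F^-$ for its value and $w(M)$ for the weight of its edges. Let $k_1$ count its paths that end in two spares, and let $k_0$ count its other components. By Lemma 6.1, $k_0=o(k)$ whp. Also,
$$w(M)\ge F^-+2\lambda k_1-3\lambda t.$$
We claim that whp
$$L(K)\ge w(M)-\lambda k.\tag{6.4}$$

We may assume that $w(M)>\lambda k$, which ensures that all path systems below have at least $\log^6m$ vertices. Open each cycle of $M$, obtaining $k_0+k_1$ disjoint paths. Then reveal the chords one at a time.

Suppose that we currently have $q$ paths. Join them into one path by $q-1$ artificial edges. Apply Lemma 6.2 at one end, and then to each resulting path at the other end. This gives at least $m^2/100$ ordered pairs of ends $(x,y)$.

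Suppose the next chord subdivides two distinct edges, one at $x$ and one at $y$. Then it closes the path, after we extend or shorten each end by half an edge. This happens with conditional probability at least $\delta$, and we call it a *success*. After deleting the artificial edges, a success leaves either one cycle or at most $q-1$ paths. It costs at most $\log^8m$ in weight.

Let $r=\lfloor\delta k/4\rfloor$. Whp we obtain a cycle within $r$ successes, which gives (6.4), or else we have $r$ successes without a cycle. In the second case, add spares at the ends of the remaining paths, discarding single vertices. This gives
$$F_0(K)\ge w(M)-(k_0+r)\log^8m-2\lambda(k_0+k_1-r)\ge F_0(K^-)+\lambda r.$$
By (6.3) and Markov's inequality, this has probability $O(1/\lambda)$. So (6.4) holds.

Consequently, whp,
$$w(M)-\lambda k\le L(K)\le F_0(K)\le F^-+O(\lambda k)\le w(M)+O(\lambda k).$$
Since $\lambda k=o(\sqrt m)$, the first assertion follows.

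For the second, apply (3.2) to a random edge. The limit $s_e$ has no atom at $0$, so $\mathbb Ew(M)/m\to\mathbb E[w_e;\,s_e>0]=h$. The variable $w(M)/m$ is uniformly integrable. It is also concentrated, by the last display and Proposition 5.3. Hence $L(K)/m\to h$. ∎

Propositions 5.3 and 6.3, together with (3.1), give parts (1) and (2) of Theorem 2.1. This completes the proof of Theorem 1.1.

## 7. Discussion

The proof separates two independent sources of fluctuation. The size of the $2$-core contributes $12h^2=8.2359\ldots$ to $\sigma^2$. The distribution of that size among the kernel edges contributes only $2(V-h^2)=0.0617\ldots$ The shape of the kernel contributes nothing at this order.

Theorem 1.1 does not settle the central limit theorem for every fixed $c>1$. Lemmas 4.3 and 4.4 use the continuity of the limiting weights, whereas for fixed $c$ the weights stay on a lattice. We have also proved only convergence in distribution, and not that $\operatorname{Var}L(G)\sim\sigma^2\varepsilon n$. It would be interesting to prove this, and to find $\mu_n$ to within $o(\sqrt{\varepsilon n})$.

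## Appendix A. Proof of (5.2)

Integrals in $x$ run over $(0,\infty)$, and integrals in $\psi$ run over $(0,\pi/3)$. We use Lemma 4.3, the substitution $|dx|=d\psi/\sin\psi$, and the identity $A^2=3B(1-B)$.

**First moments.** Write $s=X+g$ with $X$ and $g$ independent. Then
$$\mathbb Es_+=\int_{\mathbb R}\mathbb P(X>y)\,\mathbb P(g>-y)\,dy=\int A(1-B)\,dx=\frac{\sqrt3}4\int(1+\cos\psi)\,d\psi=h,$$
$$\mathbb E\Phi=\int_{\mathbb R}\mathbb P(M_2>y,\ M_1>-y)\,dy=\int(3A-A^3-3AB^2)\,dx=3h.$$
The optimal choice at a vertex consists of the edges with $s_e>0$. By symmetry between the two ends of an edge,
$$\mathbb E\Phi=3\,\mathbb E[w_e+g_{u\to v};\,s_e>0]=\tfrac32\big(\mathbb E[w_e;\,s_e>0]+\mathbb Es_+\big).$$
Hence $\mathbb E[w_e;\,s_e>0]=h$.

**Second moments.** For $x\ge0$,
$$I(x):=\mathbb E(X-x)_+=\tfrac{\sqrt3}2\psi,\qquad\mathbb E(X+x)_+=\tfrac{\pi}{2\sqrt3}-\log\big(2\sin\tfrac\psi2\big).$$
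The quantity $\frac12(u+v)_+^2$ is the area of $\{(y,y'):y<u,\ y'<v,\ y+y'>0\}$. Applying this to $(X,g)$ and to $(M_1,M_2)$ gives
$$\mathbb Es_+^2=2J_1+2J_2,\qquad\mathbb E\Phi^2=6J_1+6I(0)^2-4J_3,$$
where
$$\begin{aligned}
J_1&=\int I\,(1-A^2-B^2)\,dx=\tfrac{\sqrt3}4\int\psi\big(\cot\tfrac\psi2-\sin\psi\big)\,d\psi=\tfrac{\sqrt3}4\Big(2\mathsf C-\tfrac{\sqrt3}2+\tfrac\pi6\Big),\\
J_2&=\int2AB\;\mathbb E(X+x)_+\,dx=\tfrac{\sqrt3}2\Big(\tfrac\pi{2\sqrt3}\big(\tfrac\pi3-\tfrac{\sqrt3}2\big)+\mathsf C-\tfrac\pi6-\tfrac{\sqrt3}4\Big),\\
J_3&=\int xA^3\,dx=\tfrac{3\sqrt3}{16}\int\Big(\frac{\psi}{\sin\psi}-\cos\psi\Big)d\psi=\tfrac{3\sqrt3}{16}\Big(\tfrac53\mathsf C-\tfrac\pi6\log3-\tfrac{\sqrt3}2\Big).
\end{aligned}$$
Here we used $\mathsf C=-\int\log(2\sin\frac\psi2)\,d\psi$ and $\sum_k\sin(2k\pi/3)/k^2=\frac23\mathsf C$. Thus
$$\mathbb Es_+^2=\frac{\pi^2}6+2\sqrt3\,\mathsf C-\frac32-\frac\pi{\sqrt3},\qquad\mathbb E\Phi^2=\frac{\pi^2}2+\frac{7\sqrt3}4\mathsf C-\frac98+\frac{\sqrt3\,\pi}4+\frac{\sqrt3\,\pi}8\log3 .$$
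So $\frac23\mathbb E\Phi^2-\mathbb Es_+^2=\sigma^2/2$, and therefore $\frac23\operatorname{Var}\Phi-\operatorname{Var}s_+=\sigma^2/2-5h^2=V$. ∎
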